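# Anomalous dissipation and resonant blow-up in rapidly rotating fluids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite family of inertial waves, spread over all dyadic scales, that is exactly closed under the resonant interactions of the three-dimensional rotating Euler equations. On this family the fast-rotation limit is a lattice of Toda type with geometrically decreasing masses. This has two consequences, each for a dense set of shapes of the periodic box. First, the unforced rotating Navier–Stokes equations dissipate energy anomalously from one fixed smooth datum, as the viscosity and the Rossby number tend to zero. The time-averaged spectrum is bounded below by Kolmogorov's $-5/3$ law up to the Kolmogorov wavenumber. Second, the fast-rotation limit of the Euler equations blows up in finite time from smooth data. Hence the long-time regularity theory of Babin, Mahalov and Nicolaenko, valid for almost every box, does not extend to every box.

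## 1. Introduction

We study

$$
\partial_tu+u\cdot\nabla u+2\Omega\,e_3\times u+\nabla\pi=\nu\Delta u,\qquad \nabla\cdot u=0,\qquad u(0)=u_0, \tag{1}
$$

in a periodic box with sides $L_1,L_2,L_3$. Velocity fields are real and have mean zero. We write $\|\cdot\|$ for the $L^2$ norm with respect to normalized volume.

Let $\mathbb P$ be the Leray projection and $\mathcal L=\mathbb P(e_3\times\cdot)$. The group $e^{-s\mathcal L}$ commutes with $\Delta$ and is an isometry of every Sobolev space. So the Coriolis force does no work, and by itself it moves no energy between scales. As $\Omega\to\infty$, the field $e^{2\Omega t\mathcal L}u$ is described by the *resonant system*

$$
\partial_tw+\mathcal B(w,w)=\nu\Delta w,\qquad
\mathcal B(v,w)=\lim_{\tau\to\infty}\frac1\tau\int_0^\tau e^{s\mathcal L}\,\mathbb P\big(e^{-s\mathcal L}v\cdot\nabla e^{-s\mathcal L}w\big)\,ds. \tag{2}
$$

### 1.1 Previous results

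Constantin [9] proved a nonlinear Taylor–Proudman theorem. For $\nu=0$, the flow map $X$ satisfies $\partial_3(X-x)=O(1/\Omega)$ on a short time interval independent of $\Omega$. The proof needs a vorticity bound that is uniform in $\Omega$. The underlying question is whether fast rotation provides such a bound for arbitrarily long times, and so suppresses the three-dimensional cascade.

Babin, Mahalov and Nicolaenko [2] showed that it does on *almost every* box. On those boxes there are no strict three-wave resonances, and (2) is globally regular, with bounds that do not degenerate as $\nu\to0$. For fixed $\nu>0$ and large $\Omega$ they proved global regularity on every box [3], with bounds depending on $\nu$. Kishimoto and Yoneda [13] obtained bounds polynomial in $1/\nu$ when the squared aspect ratios are rational. They record the inviscid problem on resonant boxes as open.

In resonant cylinders, Golse, Mahalov and Nicolaenko [11] found large but finite bursts of enstrophy produced by one or two triads. They asked whether infinitely many resonant triads can produce a singularity. In $\mathbb R^3$, dispersion gives long-time regularity [14].

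Blow-up from smooth data for the non-rotating Euler equations has recently been announced [1, 15, 18]. These results do not concern the limit $\Omega\to\infty$ with a fixed datum, and we do not use them.

*Anomalous dissipation* means that $\nu\int_0^T\|\nabla u\|^2dt$ does not tend to zero with $\nu$. For the Navier–Stokes equations it was obtained by Bruè and De Lellis [5] and refined in [4, 7], using specially designed external forces that depend on $\nu$. The unforced examples of enhanced dissipation in [12] use data that depend on $\nu$. The anomaly is also known for a forced dyadic model [6]. I know of no earlier example for (1), with or without rotation, that has a fixed smooth datum and no force.

### 1.2 New results

Let $P_R$ be the Fourier projection onto $R\le|\xi|\le5R$.

**Theorem 1 (anomalous dissipation without forcing).** *There are a box $\mathbb T_*$, a divergence-free field $u_0\in C^\infty(\mathbb T_*)$, and constants $T,c,\nu_0>0$ with the following property. If $0<\nu\le\nu_0$ and $\Omega\ge e^{1/\nu}$, then the solution of (1) is smooth on $[0,T]$ and*

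$$
\nu\int_0^T\|\nabla u\|^2\,dt\ \ge\ c. \tag{3}
$$

*Moreover,*

$$
\int_0^T\|P_Ru\|^2\,dt\ \ge\ c\,R^{-2/3}\qquad\text{for all }\ 1\le R\le c\,\nu^{-3/4}. \tag{4}
$$

Energy $R^{-2/3}$ in a dyadic band is the spectrum $E(k)\sim k^{-5/3}$. By the energy identity, (4) is sharp up to constants at both ends of its range.

Call a box a *multiple* of another if each of its sides is an integer multiple of the corresponding side. By periodic extension, Theorem 1 holds on all multiples of $\mathbb T_*$, and their shapes $L_1:L_2:L_3$ are dense. In large boxes the shape is irrelevant.

**Corollary 2.** *After decreasing $c$ and $\nu_0$, let $\nu,\Omega$ be as in Theorem 1. Take any box, for instance a cube, whose sides are all at least $\Omega^2$. There is a diagonal matrix $A=I+O(\Omega^{-2})$ such that $Au_0(A^{-1}x)$ is periodic on this box, and the solution with this datum is smooth on $[0,T]$ and satisfies (3).*

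**Theorem 3 (blow-up of the fast-rotation limit).** *Let $\nu=0$. There is an explicit one-parameter family of boxes $\mathbb T_K$, containing $\mathbb T_*$, with the following property. For each $K$ there are a divergence-free $u_0\in C^\infty(\mathbb T_K)$ and $T<\infty$ such that, on every multiple of $\mathbb T_K$:*

**(a)** *The resonant system (2) has no solution in $C([0,T];H^s)$ with datum $u_0$, for any $s>5/2$.*

**(b)** *For every sufficiently large $\Omega$ there is $t_\Omega\le T$ such that the solution of (1) is smooth on $[0,t_\Omega]$ and*

$$
\|\operatorname{curl}u(t_\Omega)\|\ge\frac{\log\Omega}{2\log\log\Omega},\qquad
\Omega\,\big\|\partial_3\big(X(x,t_\Omega)-x\big)\big\|\ge\frac{\log\Omega}{3\log\log\Omega}.
$$

*These boxes include some with rational squared aspect ratios. For every prescribed $L_2/L_1$, they realize a dense set of values of $L_3/L_1$.*

Thus neither the uniform bounds of [2] nor the $O(1/\Omega)$ estimate of [9] holds for all times on all boxes. By [2], the sets of shapes in Theorems 1 and 3 must have measure zero.

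The scope of these results is as follows. Theorem 1 concerns very fast rotation and does not settle anomalous dissipation at fixed $\Omega$. Theorem 3 does not assert that (1) itself blows up at finite $\Omega$. The inviscid resonant system on the cube remains open.

### 1.3 Method

Section 3 builds a self-similar set of waves that no resonance can leave. Designing a closed resonant set in order to move energy is an idea of Colliander, Keel, Staffilani, Takaoka and Tao [8], who used finitely many generations for the cubic Schrödinger equation. Here there are infinitely many.

Section 4 interprets the resulting equations as a chain of particles with masses $r^{2j}$ and exponential springs, in the spirit of Flaschka's variables [10]. A spring of bounded energy can be compressed only by a bounded amount, and these amounts are summable. Conservation of momentum therefore forces motion or stress arbitrarily far down the chain. The number $r$ depends on the box, and $r=2^{-1/3}$ gives Kolmogorov's exponents.

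Section 5 transfers the result to (1), using a corrector as in Schochet's averaging method [16]. The only outside results needed are the standard local existence theorem for (1) and the fact that a smooth solution continues while its $H^3$ norm stays bounded.

## 2. Inertial waves

We recall the helical calculus of Waleffe [17]. For $\xi\ne0$ and $\lambda=\pm|\xi|$, a *helical vector* is a unit vector $h\in\mathbb C^3$ with $i\xi\times h=\lambda h$. It is unique up to a phase. The two signs of $\lambda$ give an orthonormal basis of $\xi^\perp$.

For $v\perp\xi$, the projection of $e_3\times v$ onto $\xi^\perp$ is $\xi_3|\xi|^{-2}\,\xi\times v$. Hence

$$
\mathcal L\,(he^{i\xi\cdot x})=-i\omega\,he^{i\xi\cdot x},\qquad \omega=\xi_3/\lambda .
$$

If $\xi_3\neq0$, the pair $(\xi,\omega)$ determines $\lambda$, and we call this pair a *wave*. Its conjugate $(-\xi,-\omega)$ has helical vector $\bar h$ and the same $\lambda$.

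We have $-\mathbb P(v\cdot\nabla v)=\mathbb P(v\times\operatorname{curl}v)$. So a wave does not interact with itself, and two waves with amplitudes $A,A'$ contribute

$$
(\lambda'-\lambda)\,AA'\ \mathbb P\big[(h\times h')\,e^{i(\xi+\xi')\cdot x}\big]. \tag{5}
$$

The operator $-\mathcal B(w,w)$ keeps exactly those helical components of (5) whose own frequency is $\omega+\omega'$.

**Lemma 4.** *Suppose three waves satisfy $\xi^{1}+\xi^{2}=\xi^{3}$, $\omega_1=p\,\omega_3$ and $\omega_2=q\,\omega_3$, where $p+q=1$. In (2), this triad contributes*

$$
\mathsf C A_1A_2\ \text{ to }\dot A_3,\qquad
-p\,\overline{\mathsf C}A_3\bar A_2\ \text{ to }\dot A_1,\qquad
-q\,\overline{\mathsf C}A_3\bar A_1\ \text{ to }\dot A_2,
$$

*where $\mathsf C=(\lambda_2-\lambda_1)\det(h_1,h_2,\bar h_3)$. Moreover,*

$$
|\mathsf C|=2^{-3/2}\,|\xi^1\times\xi^3|\ \frac{|\lambda_1-\lambda_2|\,|\lambda_1+\lambda_2+\lambda_3|}{|\lambda_1\lambda_2\lambda_3|}. \tag{6}
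$$

*Proof.* Put $D=\det(h_1,h_2,\bar h_3)$. By (5), the three coefficients are $(\lambda_2-\lambda_1)D$, $(\lambda_3-\lambda_2)\bar D$ and $(\lambda_1-\lambda_3)\bar D$. The vertical component of $\xi^1+\xi^2=\xi^3$ gives $\lambda_3=p\lambda_1+q\lambda_2$. This proves the first claim.

Let $\mathbf e$ be a unit normal to the triad. A helical vector for $(\xi,\lambda)$ with $\xi\perp\mathbf e$ is $2^{-1/2}(\mathbf e+i\lambda^{-1}\xi\times\mathbf e)$. Expand the determinant with this choice. Only the terms containing $\mathbf e$ in exactly one column survive, so

$$
|D|=2^{-3/2}\,|\xi^1\times\xi^3|\,\Big|\frac1{\lambda_1\lambda_2}+\frac1{\lambda_2\lambda_3}+\frac1{\lambda_3\lambda_1}\Big|.
$$

This is (6). ∎

## 3. A closed chain of resonances

### 3.1 The waves

Fix $K\in[3.803,\,3.805]$. From now on, constants may depend on $K$. Define positive numbers by

$$
M=\frac K{K-3},\qquad p=\frac3K,\qquad q=\frac1M,
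$$

$$
z^2=\frac{8+K^2-M^2}{16},\qquad y^2=1-z^2,\qquad \kappa^2=\frac{K^2+M^2-10}2,\qquad \chi=\frac{\kappa^2}{y^2}.
$$

Then $p+q=1$, and

$$
\begin{gathered}
4.726<M<4.736,\qquad 0.7884<p<0.7889,\qquad 0.002<z^2<0.009,\\
13.40<\kappa^2<13.46,\qquad 13.4<\chi<13.6 .
\end{gathered}\tag{7}
$$

Let $\mathbb T_K$ be the box with sides $2\pi/\kappa$, $2\pi/y$, $2\pi/z$. Its wave vectors are

$$
[\sigma_1,\sigma_2,\sigma_3]:=(\kappa\sigma_1,\,y\sigma_2,\,z\sigma_3),\qquad\sigma\in\mathbb Z^3 .
$$

Put

$$
n=[0,2,2],\qquad k=[1,-1,3],\qquad m=[-1,3,-1],
$$

$$
S=\operatorname{diag}(-2,-2,2),\qquad \rho=\operatorname{diag}(1,-1,-1).
$$

The definitions give $|n|=2$, $|k|=K$ and $|m|=M$. The maps $S$ and $\rho$ commute and preserve $|\xi_3|/|\xi|$. Write $n_j=S^jn$, $k_j=S^jk$, $m_j=S^jm$ for $j\ge0$.

*Shell $j$* consists of the following six *positive waves*, with frequencies $\omega=z\theta$, and their six conjugates.

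| type | wave vectors | $\theta$ | $\lambda$ |
|---|---|---|---|
| $n$ | $n_j,\ \rho n_j=-n_j$ | $1$ | $2^{j+1},\ -2^{j+1}$ |
| $k$ | $k_j,\ \rho k_j$ | $p$ | $2^jK,\ -2^jK$ |
| $m$ | $m_j,\ \rho m_j$ | $q$ | $-2^jM,\ 2^jM$ |

Let $\mathcal M$ be the union of all shells. Since $p+q=1$, it contains the resonant triads

$$
k_j+m_j=n_j,\qquad k_j+\rho m_j=n_{j+1},\qquad\text{and their images under }\rho. \tag{8}
$$

### 3.2 There are no other resonances

**Lemma 5.** *There is $\gamma>0$ such that any two waves $(\xi,\omega),(\xi',\omega')\in\mathcal M$ satisfy one of the following, with $\eta=\xi+\xi'$.*

1. *Their interaction (5) vanishes.*
2. *$\eta\ne0$ and $\big|\,|\omega+\omega'|-|\eta_3|/|\eta|\,\big|\ge\gamma$.*
3. *$(\eta,\omega+\omega')\in\mathcal M$, and up to rearrangement and conjugation the three waves form a triad in (8).*

*Proof.* Up to conjugation, we must consider sums and differences of two positive waves. From now on $\xi,\xi'$ denote these positive waves, with frequencies $z\theta,z\theta'$. Set

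$$
\eta=\xi'\pm\xi,\qquad \Theta=|\theta'\pm\theta| .
$$

Using $S$ and $\rho$, we may assume that $\xi\in\{n,k,m\}$ and that $\xi'$ lies in shell $g\ge0$. When $g=0$, we may also assume that the type of $\xi'$ does not come after that of $\xi$ in the order $n,k,m$.

*Degenerate cases.* If $\eta=0$, then in (5) either the two eigenvalues agree or the two helical vectors are parallel. So case 1 holds. If $\Theta=0$, we are subtracting waves of the same type, and a resonance requires $\xi_3=\xi_3'$. Then $\lambda=\lambda'$, and again case 1 holds.

*Reduction to a finite list.* In all other cases, resonance means $\Theta|\eta|=|\eta_3|/z$. We have $|\xi_3|/z=\theta|\xi|$, and likewise for $\xi'$. The triangle inequality therefore gives the necessary condition

$$
|\Theta-\theta'|\,|\xi'|\le(\Theta+\theta)\,|\xi| . \tag{9}
$$

This bounds $2^g$. If $\xi=n$ and $\xi'$ has type $k$ or $m$, it gives $2^g<1.5$. For the sum of $\xi=k$ and a wave of type $m$, it gives $2^g<1.9$. By our convention for $g=0$, these cases disappear. The bounds in the remaining cases are in the table below.

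*The finite list.* For $\eta=[\sigma_1,\sigma_2,\sigma_3]\neq0$, resonance is equivalent to

$$
\Phi(\eta):=\frac{\chi\sigma_1^2+\sigma_2^2}{\sigma_3^2}\ =\ \Phi_\Theta:=1+\frac{\Theta^{-2}-1}{y^2}.
$$

From (7), and from the lengths of $k$ and $m$, we get

$$
\begin{gathered}
\Phi_2\in[0.24,0.25],\qquad \Phi_{1+p}\in[0.30,0.32],\qquad \Phi_{2p}\in[0.39,0.41],\\
\Phi_{1+q}\in[0.67,0.69],\qquad \Phi_1=1,\qquad \Phi_p=\tfrac{\chi+1}9\in[1.60,1.63],\\
\Phi_{p-q}\in[2.99,3.04],\qquad \Phi_{2q}\in[5.5,5.7],\qquad \Phi_q=\chi+9\in[22.4,22.6].
\end{gathered}
$$

The table lists every remaining nonzero $\eta$, with the signs of its entries dropped. The first column gives $\xi$ and then the type of $\xi'$. Semicolons separate successive values of $g$. These start at $g=0$, except in the fourth row, where only $g=1$ occurs. After each unstarred vector we give $\Phi(\eta)$ at $\chi=13.5$, rounded. Over the range (7), each $\Phi(\eta)$ differs from its value at $13.5$ by less than 1%.

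| pair | $\Theta$ | $2^g\le$ | $\eta$ and $\Phi(\eta)$ |
|---|---|---|---|
| $n+n$ | $2$ | 3 | [0,4,4] 1; [0,2,6] 0.11, [0,6,2] 9 |
| $k\pm n$ | $1+p,\ q$ | 6.3 | [1,1,5] 0.58, [1,3,1]★; [1,5,7] 0.79, [1,3,1]★; [1,7,11] 0.52, [1,9,5] 3.78 |
| $k+k$ | $2p$ | 3 | [2,2,6] 1.61, [2,0,0] ∞; [1,1,9] 0.18, [1,3,3] 2.5 |
| $k-m$ | $p-q$ | 3.1 | [1,5,5] 1.54, [1,7,1] 62.5 |
| $m\pm n$ | $1+q,\ p$ | 15.96 | [1,5,1] 38.5, [1,1,3]★; [1,7,5] 2.5, [1,1,3]★; [1,11,7] 2.74, [1,5,9] 0.48; [1,13,15] 0.81, [1,19,17] 1.30 |
| $m+k$ | $1$ | 7.2 | [0,2,2]★, [0,4,4]★; [3,5,5] 5.86, [3,1,7] 2.5; [3,1,11] 1.012, [3,7,13] 1.009 |
| $m-k$ | $p-q$ | 4.7 | [2,4,4] 4.38, [2,2,2] 14.5; [1,1,7] 0.30, [1,5,5] 1.54; [5,7,13] 2.29, [5,1,11] 2.80 |
| $m+m$ | $2q$ | 3 | [2,6,2] 22.5, [2,0,0] ∞; [1,3,3] 2.5, [1,9,1] 94.5 |

The bound in the fifth row is $M(M+2)/2<15.96$. The only near coincidences are $[3,1,11]$ and $[3,7,13]$. Each is resonant exactly when $\chi=40/3$, which (7) excludes.

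Hence the only resonances are the starred ones, with $\Theta=q$, $p$ and $1$ respectively. They are

$$
\begin{gathered}
n-k=m,\qquad n_1-k=\rho m,\qquad n-m=k,\qquad \rho n_1-m=\rho k,\\
m+k=n,\qquad m+\rho k=\rho n_1 .
\end{gathered}
$$

All of these belong to (8).

*Uniformity.* As $g\to\infty$, we have $|\eta_3|/|\eta|\to z\theta'$. In every case $|\Theta-\theta'|\ge q$. So all but finitely many normalized pairs satisfy case 2 with $\gamma=zq/2$. Decreasing $\gamma$ covers the remaining non-resonant pairs. ∎

### 3.3 The equations on the chain

By (6), the two triads displayed in (8) have $|\mathsf C|=2^j\alpha$ and $|\mathsf C|=2^j\beta$ respectively, where

$$
\alpha=\frac{\sqrt{\kappa^2+16y^2z^2}\,(K+M)(K-M+2)}{2^{3/2}KM},\qquad
\beta=\frac{\sqrt{\kappa^2+4y^2z^2}\,(M-K)(K+M+4)}{2^{3/2}KM}.
$$

We now fix the phases. For positive waves we impose $h_{\rho\xi}=-\rho\bar h_\xi$. This is a helical vector with the required eigenvalue $-\lambda$, and the rule is an involution. Applying $\rho$ to a triad sends the determinant $D$ to $-\bar D$ and each $\lambda$ to $-\lambda$. It therefore sends $\mathsf C$ to $\overline{\mathsf C}$.

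Choose $h_{n_0}$ and all $h_{k_j}$ arbitrarily. Inductively, choose the phase of $h_{m_j}$ so that the first triad in (8) has $\mathsf C=-2^j\alpha$. Then choose the phase of $h_{n_{j+1}}$ so that the second has $\mathsf C=2^j\beta$. Their images under $\rho$ have the same real coefficients.

In shell $j$, give the real amplitude $a_j$ to the four waves of type $n$, the amplitude $b_j$ to the four of type $k$, and $d_j$ to the four of type $m$. The resulting field $w=\sum_{\mathcal M}A\,he^{i\xi\cdot x}$ is real and divergence free. Distinct waves are orthogonal, so

$$
\|w\|^2=4\sum_j(a_j^2+b_j^2+d_j^2),\qquad
\|\nabla w\|^2=4\sum_j4^j(4a_j^2+K^2b_j^2+M^2d_j^2). \tag{10}
$$

Lemmas 4 and 5 now give the following exact reduction.

**Proposition 6.** *Suppose only finitely many amplitudes are nonzero. Then $w$ solves (2) on $\mathbb T_K$, and on every multiple of it, if and only if*

$$
\begin{aligned}
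\dot a_j&=2^{j-1}\beta\,b_{j-1}d_{j-1}-2^j\alpha\,b_jd_j-4\nu4^ja_j,\\
\dot b_j&=p\,2^j(\alpha a_j-\beta a_{j+1})\,d_j-K^2\nu4^jb_j,\\
\dot d_j&=q\,2^j(\alpha a_j-\beta a_{j+1})\,b_j-M^2\nu4^jd_j,
\end{aligned}\tag{11}
$$

*for all $j\ge0$, where $b_{-1}=d_{-1}=0$.*

The decisive parameter is

$$
r=r(K)=\frac\alpha\beta=\sqrt{\frac{\kappa^2+16y^2z^2}{\kappa^2+4y^2z^2}}\cdot\frac{K+M}{K+M+4}\cdot\frac{2-(M-K)}{M-K}.
$$

The three factors lie in $[1,1.005]$, $[0.680,0.682]$ and $[1.143,1.171]$. Hence

$$
0.77<r<0.81 . \tag{12}
$$

At the endpoints,

$$
r(3.803)=0.7795\ldots\ <\ 2^{-1/3}=0.7937\ldots\ <\ r(3.805)=0.7994\ldots
$$

By continuity there is $K_*$ with $r(K_*)=2^{-1/3}$. We set $\mathbb T_*=\mathbb T_{K_*}$.

### 3.4 The initial datum

For each $K$, let $u_0$ be the field with amplitudes

$$
a_0=1,\qquad a_j=0\ \ (j\ge1),\qquad b_j=\exp(-2^{j/2}),\qquad d_j=0 . \tag{13}
$$

It is smooth, and in fact of Gevrey class 2.

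For $J\ge1$, modify (13) by setting $b_j=0$ for $j\ge J$. Let $w^J$ be the corresponding solution of (11), in which $b_j=d_j=a_{j+1}=0$ for all $j\ge J$ and all times. This is a finite system of ordinary differential equations. It satisfies

$$
\|w^J(t)\|^2+2\nu\int_0^t\|\nabla w^J\|^2\,ds=\|w^J(0)\|^2\le8 . \tag{14}
$$

So $w^J$ exists for all $t\ge0$. By Proposition 6, it is an exact solution of (2).

## 4. The cascade

For the solution $w^J$, put

$$
I_l=\int_0^T(a_l^2+b_l^2+d_l^2)\,dt .
$$

**Proposition 7.** *There are $T,c_0>0$, depending only on $K$, such that for all $J\ge1$, $0\le l\le J$ and $0\le\nu\le1$,*

$$
\nu\max\{(2/r)^l,(2r)^{2l}\}\le c_0\quad\Longrightarrow\quad I_l\ge c_0\min\{r^{2l},(2r)^{-l}\}.
$$

*In particular,*

$$
I_l\ge c_0\,(0.59)^l\qquad\text{if }\nu=0, \tag{15}
$$

$$
I_l\ge c_0\,2^{-2l/3}\qquad\text{if }K=K_*\text{ and }\nu\,2^{4l/3}\le c_0 . \tag{16}
$$

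*Proof.* For now let $T>0$ be arbitrary. The constants $C$ below are independent of $T,J,l,\nu$. Define

$$
\zeta_j=r^{-j}\int_0^Ta_j\,dt .
$$

One may think of $\zeta_j$ as the displacement of a particle with mass $r^{2j}$ and momentum $r^ja_j$.

*Step 1: compression is bounded.* Fix $j<J$ and put

$$
B=\frac{b_j}{\sqrt p},\qquad D=\frac{d_j}{\sqrt q},\qquad f=\sqrt{pq}\;2^j(\alpha a_j-\beta a_{j+1}).
$$

Then

$$
\dot B=fD-K^2\nu4^jB,\qquad \dot D=fB-M^2\nu4^jD .
$$

Since $K<M$,

$$
\frac d{dt}(B^2-D^2)\ge-2M^2\nu4^j\,(B^2-D^2).
$$

Initially $B>0=D$, so $B>|D|$ for all time. Using $K<M$ and $B>0$, we obtain

$$
\frac d{dt}\log(B+D)\ge f-M^2\nu4^j .
$$

Initially $B+D\ge\exp(-2^{j/2})$, and at all times $B+D\le C$ by (14). Therefore

$$
\sqrt{pq}\;\alpha\,(2r)^j(\zeta_j-\zeta_{j+1})=\int_0^Tf\,dt\le C\,2^{j/2}+C\nu4^jT .
$$

By (12), $2r>\sqrt2$. Dividing by $(2r)^j$ and summing gives

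$$
\zeta_j\le\zeta_l+C+C\nu T(2/r)^l\qquad(0\le j\le l). \tag{17}
$$

*Step 2: momentum balance.* Let $\mathcal P=\sum_{j\le l}r^ja_j$, so that $\mathcal P(0)=1$. Because $r\beta=\alpha$, the nonlinear terms in (11) telescope:

$$
\dot{\mathcal P}=-\alpha(2r)^l\,b_ld_l-4\nu\sum_{j\le l}(4r)^ja_j .
$$

By Cauchy–Schwarz and (14),

$$
\nu\sum_{j\le l}(4r)^j\!\int_0^T\!|a_j|\,dt
\le\Big(\nu\sum_j4^j\!\int_0^T\!a_j^2\,dt\Big)^{1/2}\Big(\nu T\sum_{j\le l}(2r)^{2j}\Big)^{1/2}
\le C(\nu T)^{1/2}(2r)^l .
$$

Hence, on $[0,T]$,

$$
\mathcal P(t)\ge1-C(2r)^lI_l-C(\nu T)^{1/2}(2r)^l . \tag{18}
$$

*Step 3: the centre of mass.* We have

$$
\int_0^T\mathcal P\,dt=\sum_{j\le l}r^{2j}\zeta_j,\qquad \sum_{j\ge0}r^{2j}<\infty,\qquad |\zeta_l|\le r^{-l}(TI_l)^{1/2}.
$$

Bound the integral from below by (18), and the sum from above by (17). This gives, for some $C_0=C_0(K)$,

$$
T\le C_0\Big[1+(Tr^{-2l}I_l)^{1/2}+T(2r)^lI_l+T\nu(2/r)^l+T^{3/2}\big(\nu(2r)^{2l}\big)^{1/2}\Big].
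$$

Fix $T=2C_0$. The last four terms in the bracket then sum to at least 1. So, for a sufficiently small $c_0\in(0,1)$, the four numbers

$$
r^{-2l}I_l,\qquad (2r)^lI_l,\qquad \nu(2/r)^l,\qquad \nu(2r)^{2l}
$$

cannot all be at most $c_0$. This proves the implication.

Estimate (15) follows from (12). For (16), note that $r=2^{-1/3}$ gives $r^{-2}=2r=2^{2/3}$ and $2/r=(2r)^2=2^{4/3}$. ∎

From now on, $T$ is the time given by Proposition 7.

## 5. From the chain to the fluid

For large $\Omega$, let $J$ be the least integer such that $N:=2^J\ge(\log\Omega)^2$. Put

$$
W(t)=e^{-2\Omega t\mathcal L}w^J(t),\qquad \Gamma=\frac{\log\Omega}{\log\log\Omega}.
$$

Every fixed power of $N$ is $\Omega^{o(1)}$. All $o(1)$ terms below refer to $\Omega\to\infty$ and are uniform in $\nu\in[0,1]$ and $t\in[0,T]$.

**Proposition 8.** *There is $\Omega_0$ with the following property. Let $\Omega\ge\Omega_0$, $0\le\nu\le1$ and $\tau\le T$, and suppose that*

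$$
\int_0^\tau\|\nabla W\|\,dt\le T\,\Gamma . \tag{19}
$$

*Then the solution $u$ of (1) with datum (13) is smooth on $[0,\tau]$, and*

$$
\sup_{[0,\tau]}\|u-W\|_{H^3}\le\Omega^{-1/2}.
$$

*Proof.* *Step 1: removing the non-resonant terms.* Expand the nonlinearity into helical components using (5). Since $w^J$ solves (2), the resonant terms cancel, and

$$
\partial_tW+2\Omega\mathcal LW-\nu\Delta W+\mathbb P(W\cdot\nabla W)=-\sum_\iota c_\iota(t)\,h_\iota\,e^{i(\eta_\iota\cdot x+2\Omega\omega_\iota t)} .
$$

The sum has $O(J^2)$ terms, with $0<|\eta_\iota|\le CN$. By Lemma 5, the frequency $\hat\omega_\iota$ of the helical mode $h_\iota e^{i\eta_\iota\cdot x}$ satisfies $|\omega_\iota-\hat\omega_\iota|\ge\gamma$. Each $c_\iota$ is a product of two amplitudes and a constant of size $O(N)$. By (11) and (14), $|c_\iota|+|\dot c_\iota|\le CN^3$.

Define the real, divergence-free fields

$$
V=\sum_\iota\frac{c_\iota(t)\,h_\iota\,e^{i(\eta_\iota\cdot x+2\Omega\omega_\iota t)}}{2i\Omega(\omega_\iota-\hat\omega_\iota)},\qquad U=W+V .
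$$

Let $V'$ be the same sum with $\dot c_\iota$ in place of $c_\iota$. Then

$$
\begin{aligned}
F&:=\partial_tU+2\Omega\mathcal LU-\nu\Delta U+\mathbb P(U\cdot\nabla U)\\
&=V'-\nu\Delta V+\mathbb P(W\cdot\nabla V+V\cdot\nabla W+V\cdot\nabla V).
\end{aligned}
$$

The discarded tail of the datum satisfies

$$
\|u_0-w^J(0)\|_{H^3}\le CN^3e^{-\sqrt N}\le CN^3/\Omega .
$$

Consequently,

$$
\|V\|_{C^5}+\|F\|_{H^3}+\|u_0-U(0)\|_{H^3}\le\Omega^{-1+o(1)} . \tag{20}
$$

*Step 2: stability.* The difference $v=u-U$ solves

$$
\partial_tv+2\Omega\mathcal Lv-\nu\Delta v=-\mathbb P(U\cdot\nabla v+v\cdot\nabla U+v\cdot\nabla v)-F .
$$

Set

$$
Y^2=\sum_{|\mu|\le3}N^{-2|\mu|}\|\partial^\mu v\|^2,\qquad G=\sum_{s=1}^4N^{1-s}\|\nabla^sU\|_{L^\infty}.
$$

In the energy estimate for $Y$, the Coriolis term vanishes and the viscous term has a favourable sign. The top-order transport terms vanish by incompressibility. By the Leibniz rule, the other terms linear in $v$ contribute at most $CGY^2$. The term $v\cdot\nabla v$ contributes at most $C\|v\|_{H^3}^3\le CN^9Y^3$. Thus

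$$
\dot Y\le C(G+N^9Y)\,Y+C\|F\|_{H^3}. \tag{21}
$$

Each shell contains only twelve waves. By (10), (20) and Cauchy–Schwarz,

$$
G\le1+C\sum_{j\le J}2^j\big(|a_j|+|b_j|+|d_j|\big)\le1+C\sqrt J\,\|\nabla W\| .
$$

Since $J=O(\log\log\Omega)$, assumption (19) gives $\int_0^\tau G\,dt=o(\log\Omega)$.

As long as $N^9Y\le1$, Gronwall's inequality and (20) give $Y\le\Omega^{-1+o(1)}$. For large $\Omega$ this is much smaller than $N^{-9}$. By continuity and the $H^3$ continuation criterion, $u$ is smooth and the bound holds on all of $[0,\tau]$. Finally,

$$
\|u-W\|_{H^3}\le CN^3Y+\|V\|_{H^3}\le\Omega^{-1+o(1)}.\qquad ∎
$$

## 6. Proofs of the main results

### Proof of Theorem 1

Take $K=K_*$, with $\nu$ small and $\Omega\ge e^{1/\nu}$. By (14),

$$
\int_0^T\|\nabla W\|\,dt\le2(T/\nu)^{1/2}\le2(T\log\Omega)^{1/2}\le T\Gamma .
$$

So Proposition 8 applies with $\tau=T$.

Let $1\le R\le(c_0/\nu)^{3/4}$, and choose $l\ge0$ with $2^l\le R<2^{l+1}$. Then $\nu2^{4l/3}\le c_0$. Also $l\le J$, because $N\ge\nu^{-2}$. The wave vectors of shell $l$ have lengths in $[2^{l+1},M2^l]\subset[R,5R]$. By (16),

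$$
\int_0^T\|P_RW\|^2dt\ge4I_l\ge4c_0R^{-2/3}. \tag{22}
$$

The right side is at least a constant times $\nu^{1/2}$. On the other hand, $\int_0^T\|u-W\|^2dt\le Te^{-1/\nu}$. Hence, for small $\nu$,

$$
\int_0^T\|P_Ru\|^2dt\ge c_0R^{-2/3}.
$$

This proves (4). Taking $R=(c_0/\nu)^{3/4}$ gives

$$
\nu\int_0^T\|\nabla u\|^2dt\ge\nu R^2\int_0^T\|P_Ru\|^2dt\ge c_0\,\nu R^{4/3}=c_0^2 .\qquad ∎
$$

### Proof of Corollary 2

A box with all sides at least $\Omega^2$ is a multiple of $A\mathbb T_*$ for some diagonal $A=I+O(\Omega^{-2})$. So it suffices to work on $A\mathbb T_*$.

For a field $v$ on $\mathbb T_*$, write $v^A(x)=Av(A^{-1}x)$. This operation preserves incompressibility, and

$$
\partial_tU^A+U^A\cdot\nabla U^A=(\partial_tU+U\cdot\nabla U)^A .
$$

The field $U$ of Section 5 solves (1) with residual $F$. Its Coriolis, viscous and pressure-gradient terms have size at most $\Omega^{1+o(1)}$ in $H^3$. Compose the pressure with $A^{-1}$. Each of these three terms then differs from its transform by at most $|A-I|\,\Omega^{1+o(1)}$.

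So $U^A$ has residual $\Omega^{-1+o(1)}$ in $H^3$. Step 2 of Proposition 8 applies to $U^A$ and $u_0^A$, with constants uniform for $A$ near $I$. The solution is therefore smooth on $[0,T]$ and stays within $\Omega^{-1/2}$ of $W^A$ in $H^3$. Since $\|\nabla W^A\|\ge\frac12\|\nabla W\|$, estimate (22) at $R=(c_0/\nu)^{3/4}$ gives (3). ∎

### Proof of Theorem 3

**(a)** Suppose that $w\in C([0,T];H^s)$, with $s>5/2$, solves (2) with $\nu=0$ and datum (13). The difference $v=w^J-w$ satisfies

$$
\partial_tv+\mathcal B(w^J,v)+\mathcal B(v,w)=0 .
$$

The averaging formula (2) and the isometry property of the group give

$$
\langle\mathcal B(w^J,v),v\rangle=0,\qquad |\langle\mathcal B(v,w),v\rangle|\le C\|w\|_{H^s}\|v\|^2 .
$$

Hence $w^J\to w$ in $C([0,T];L^2)$ as $J\to\infty$. The bound (15) is uniform in $J$, so it passes to the limit. For every $l$,

$$
\int_0^T\|\nabla w\|^2dt\ge16\,c_0\,4^l(0.59)^l .
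$$

Letting $l\to\infty$ gives a contradiction.

**(b)** Take $J$ and $W$ as in Section 5, with $\nu=0$. By (10) and (15) with $l=J$, for large $\Omega$,

$$
\int_0^T\|\nabla W\|^2dt\ge16\,c_0\,(2.36)^J\ge16\,c_0(\log\Omega)^2>T\,\Gamma^2 .
$$

Since $\|\nabla W(0)\|\le\|\nabla u_0\|<\Gamma$, there is a first time $t_\Omega\le T$ with $\|\nabla W(t_\Omega)\|=\Gamma$. Proposition 8 applies with $\tau=t_\Omega$ and gives

$$
\|\operatorname{curl}u(t_\Omega)\|=\|\nabla u(t_\Omega)\|\ge\Gamma-1 .
$$

We turn to the flow map. Let $Z$ be obtained from $W$ by dividing each wave $(\xi,\omega)$ by $2i\Omega\omega$. Since $|\omega|\ge zq$ on $\mathcal M$, we have on $[0,t_\Omega]$

$$
\|Z\|_{C^2}+\|W-\partial_tZ\|_{C^1}\le\Omega^{-1+o(1)},\qquad \|u\|_{C^1}\le\Omega^{o(1)} .
$$

Thus $E=u-\partial_tZ-u\cdot\nabla Z$ satisfies $\|E\|_{C^1}\le C\Omega^{-1/2}$. Integrating along trajectories,

$$
X(x,t)=x+Z(X(x,t),t)-Z(x,0)+\int_0^tE(X(x,s),s)\,ds .
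$$

Differentiating in $x$ gives $\sup|\nabla X-I|\le C\Omega^{-1/2}\sup|\nabla X|$. Hence $|\nabla X|\le2$ for large $\Omega$.

The Cauchy formula for the total vorticity $\operatorname{curl}u+2\Omega e_3$, as used in [9], reads

$$
2\Omega\,\partial_3(X-x)=(\operatorname{curl}u)\circ X-(\nabla X)\operatorname{curl}u_0 .
$$

The map $X$ preserves volume. At time $t_\Omega$, the right side therefore has norm at least $\Gamma-1-2\|\operatorname{curl}u_0\|$. This exceeds $2\Gamma/3$ for large $\Omega$, which proves (b).

**The boxes.** If $K$ is rational, then so are $\kappa^2,y^2,z^2$. So $\mathbb T_K$ has rational squared aspect ratios.

The multiples of $\mathbb T_K$ realize all ratios

$$
L_2/L_1\in\sqrt\chi\;\mathbb Q_{>0},\qquad L_3/L_1\in(\kappa/z)\,\mathbb Q_{>0},
$$

and these two ratios can be chosen independently. The continuous function $\chi(K)$ is not constant: its endpoint values are $13.47\ldots$ and $13.52\ldots$. Hence any prescribed $L_2/L_1$ lies in $\sqrt{\chi(K)}\,\mathbb Q_{>0}$ for some $K$. For that $K$, the available values of $L_3/L_1$ are dense. ∎
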